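\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\med}{\operatorname{med}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The critical index for the twisted Laplacian]{The critical Bochner--Riesz index for the\\ twisted Laplacian in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical index for $L^p$ Bochner--Riesz summability of the twisted Laplacian on $\R^{2d}$, $d\ge2$, for all $p$ outside one short interval and its dual. With $\gamma=|1/p-1/2|$, the index equals
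\[
\max\big\{0,\ \tfrac15\big((2d+1)\gamma-\tfrac12\big),\ 2d\gamma-\tfrac12\big\}
\]
unless $\frac1{4d}<\gamma<\frac1{4d-2}$, and it is never smaller. The middle term has no Euclidean counterpart. The upper bounds use the recent Euclidean local smoothing and cone square function theorems.
\end{abstract}

\maketitle

\section{Introduction}

Let $n=2d$, and let $J(x,y)=(y,-x)$ be the complex structure of $\R^n=\R^d\times\R^d$. The twisted Laplacian is the Schr\"odinger operator with constant magnetic field
\[
\cL=|D-\tfrac12Jz|^2,\qquad D=-i\nabla,\quad z\in\R^n .
\]
Its spectrum consists of the eigenvalues $\mu\in2\N_0+d$, and we write $\Pi_\mu$ for the corresponding projections (see \cite{Th}). The Bochner--Riesz problem for $\cL$ asks for the critical index
\[
\delta_\cL(p)=\inf\Big\{\delta>0:\ \sup_{\lambda>0}\|S^\delta_\lambda(\cL)\|_{p\to p}<\infty\Big\},\qquad
S_\lambda^\delta(\cL)=\sum_\mu\Big(1-\frac\mu\lambda\Big)_+^\delta\Pi_\mu .
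\]
For $1\le p<\infty$, this is the threshold for the convergence of $S^\delta_\lambda(\cL)f$ in $L^p$. Throughout, $\gamma=|1/p-1/2|$.

For the Laplacian on $\R^n$ the corresponding index is
\[
\delta_\circ(p,n)=\max\{0,\,n\gamma-\tfrac12\}.
\]
This was proved for $n=2$ by Carleson and Sj\"olin \cite{CS}. In higher dimensions it follows from OpenAI's recent proof of the local smoothing conjecture \cite{OAI}; an exposition is given by Wang \cite{Wa}.

Transplantation \cite{KST} shows that $\delta_\cL(p)\ge\delta_\circ(p,2d)$, and equality has been conjectured. After the work of Thangavelu \cite{Th} and Ratnakumar--Rawat--Thangavelu \cite{RRT}, Stempak and Zienkiewicz \cite{SZ} proved equality for $\max(p,p')\ge2(2d+1)/(2d-1)$. Their method rests on $L^2$--$L^p$ bounds for $\Pi_\mu$, and by Koch and Ricci \cite{KR} it goes no further. Lee and Ryu \cite{LR} reached $\max(p,p')>2(3d+1)/(3d-1)$ for the problem localized to compact sets. Jeong, Lee and Ryu \cite{JLR} then proved the conjecture for $d=1$ and all $p$.

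In this article we compute $\delta_\cL(p)$ for $d\ge2$, apart from a range of $p$ of length $O(d^{-2})$. The answer is not the conjectured one. Set
\[
\delta_\ast(p)=\max\big\{\delta_\circ(p,2d),\ \tfrac15\,\delta_\circ(p,2d+1)\big\}.
\]

\begin{thm}\label{main}
Let $d\ge2$ and $1\le p\le\infty$. Then $\delta_\cL(p)\ge\delta_\ast(p)$, and equality holds whenever $\gamma\notin(\frac1{4d},\frac1{4d-2})$. Thus, for $p\ge2$,
\[
\delta_\cL(p)=\begin{cases}
0,& 2\le p\le2+\frac1d,\\[2pt]
\frac15\big(d-\frac{2d+1}p\big),& 2+\frac1d\le p\le\frac{4d}{2d-1},\\[2pt]
\frac{2d-1}2-\frac{2d}p,& 2+\frac1{d-1}\le p\le\infty .
\end{cases}
\]
\end{thm}

In particular, the index is found on the whole range where it was predicted to vanish. At $p=4d/(2d-1)$ it equals $1/(20d)$. The third line enlarges the range of \cite{SZ} for every $d\ge2$, and for $d\ge4$ it also goes beyond the local range of \cite{LR}.

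We do not settle the interval $\frac{4d}{2d-1}<p<2+\frac1{d-1}$. There the proof places $\delta_\cL(p)$ between $\delta_\ast(p)$ and the linear interpolant, in $1/p$, of the two endpoint values. The lower bound in Theorem \ref{main} uses no recent result. The upper bounds use the preprints \cite{OAI} and \cite{Te}, through the Euclidean estimates stated in Theorem \ref{euclid}.

To explain the number $1/5$, scale the magnetic orbits to circles of size one and let $h$ be the wavelength. The orbits can be straightened in two ways. The lens transform \cite{Ni} turns them exactly into lines in $\R^{n+1}$, but this costs one dimension. In a rotating frame, as in Larmor's theorem, arcs of length $r$ become light rays in $\R^{1+n}$ up to an error $r^3$. This costs no dimension, because the cone in $\R^{1+n}$ has the same critical exponent as the sphere in $\R^n$. The error is smaller than the width $(hr)^{1/2}$ of a wave packet exactly when $r\le h^{1/5}$. We use light rays below this scale and lines above it. The resulting loss really occurs: there is a family of orbits which stay within $r^3$ of a hyperboloid for time $r$ and then separate. For large $p$ we remove the loss by projecting to $\R^{n-1}$.

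Several ingredients have precedents. Passing from constant to variable coefficients one scale at a time goes back to \cite{BHS,GLMX}. The projection argument uses the smoothing of the X-ray transform which underlies Marstrand-type theorems. The lower bound follows Fefferman's scheme \cite{Fe}. Compression of curved tubes was found by Bourgain \cite{Bo} and, on manifolds, by Minicozzi--Sogge and Sogge \cite{MS,So}; see also \cite{DGGZ}. Ruled quadrics in $\R^4$ appear in the Kakeya problem in \cite{GZ}.

\medskip
\noindent{\it Organization.}
Section \ref{s2} reduces Theorem \ref{main} to estimates at three exponents and a lower bound, and proves the first estimate. Section \ref{s3} bounds the mass carried by a family of orbits. The other two estimates are proved in Sections \ref{s4} and \ref{s5}, and the lower bound in Section \ref{s6}.

\medskip
\noindent{\it Notations.}
We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. For $q\ge1$ put $p_q=2q'$, so that $\gamma=1/(2q)$ at $p=p_q$. For a large integer $N$ let $\omega_\rho(x)=\rho^{-n}(1+|x/\rho|^2)^{-N}$. A function $W\ge0$ is \emph{slowly varying at scale $\rho$} if $W(x+a)\lesssim(1+|a|/\rho)^{2N}W(x)$. This holds for $w*\omega_\rho$ whenever $w\ge0$.

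\section{Reduction to three key estimates}\label{s2}

\subsection{Dyadic decomposition}
Theorem \ref{main} is a consequence of the next two propositions.

\begin{prop}\label{upper}
Let $\psi$ range over a bounded subset of $C_c^\infty([-1,1])$, and let $1\le K\le4\lambda$. For $p\in\{p_{n+1},p_n,p_{n-1},\infty\}$ and $\ep>0$,
\begin{equation}\label{key}
\|\psi(K^{-1}(\cL-\lambda))\|_{p\to p}\lesssim_\ep(\lambda/K)^{\delta_\ast(p)+\ep}.
\end{equation}
The four values of $\delta_\ast(p)$ are $0$, $\frac1{10n}$, $\frac1{2(n-1)}$ and $\frac{n-1}2$.
\end{prop}

\begin{prop}\label{lower}
If $\delta\ge0$ and $\|\Pi_\mu\|_{p\to p}\lesssim\mu^\delta$ for all $\mu$, then $\delta\ge\frac15((n+1)\gamma-\frac12)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By duality we may take $p\ge2$. The function $\delta_\ast$ is affine in $1/p$ on each of $[2,p_{n+1}]$, $[p_{n+1},p_n]$ and $[p_{n-1},\infty]$. Interpolation therefore extends \eqref{key} to these intervals. A dyadic partition of unity writes $S_\lambda^\delta(\cL)$ as
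\[
\sum_{1\le K\le4\lambda}(K/\lambda)^\delta\psi_K(K^{-1}(\cL-\lambda)),\qquad K\text{ dyadic},
\]
with $\psi_K$ bounded in $C_c^\infty([-1,1])$, plus at most one term $O(\lambda^{-\delta})\Pi_\mu$ with $|\lambda-\mu|\le1$. The last term is covered by \eqref{key} with $K=1$. The sum is uniformly bounded if $\delta>\delta_\ast(p)$.

Conversely, suppose that the means of order $\delta$ are uniformly bounded. We apply the formula $m(\cL)=c_\delta\int_0^\infty m^{(\delta+1)}(s)s^\delta S_s^\delta(\cL)\,ds$, in which $m^{(\delta+1)}$ is the Weyl derivative, to a unit bump $m$ centred at $\mu$. This gives $\|\Pi_\mu\|_{p\to p}\lesssim\mu^\delta$. Proposition \ref{lower} and \cite{KST} now yield $\delta\ge\delta_\ast(p)$.
\end{proof}

\subsection{Scaling}
Put $h=K/(2\lambda)$ and $b=1/K\le1$. All constants will be independent of $b$. The substitution $z=2K^{-1}\lambda^{1/2}x$ turns $K^{-1}(\cL-\lambda)$ into $(P-\frac12)/h$, where
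\[
P=\tfrac12|hD-bJx|^2=\tfrac12|hD|^2+\tfrac12b^2|x|^2-bL,\qquad L=\la Jx,hD\ra .
\]
The operator $P$ commutes with the rotations $e^{tJ}$ and with the magnetic translations $f\mapsto e^{ib\la Ja,x\ra/h}f(x-a)$. Up to a unimodular factor, $e^{-itP/h}$ has period $\pi/b$. With $s(t)=b^{-1}\sin bt$, its kernel is (see \cite{Th})
\begin{equation}\label{mehler}
c\,(hs(t))^{-d}\exp\frac ih\Big(\frac{\cos bt}{2s(t)}|x-y|^2+b\la Jy,x\ra\Big).
\end{equation}
From now on $z=(y,v)$ denotes a position and a velocity, and $\xi=v+bJy$ is the momentum. The classical flow $z(t)=(y(t),v(t))$ preserves $dy\,dv$ and is given by
\begin{equation}\label{orbit}
y(t)=y+s(t)e^{-btJ}v=e^{-btJ}\big(y\cos bt+s(t)\xi\big),\qquad v(t)=e^{-2btJ}v .
\end{equation}

Gaussian bounds for the heat kernel and finite propagation speed give the following standard estimate. If $m$ is supported in a fixed interval and $|m^{(j)}|\lesssim_jA^j$ with $A\ge1$, then
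\begin{equation}\label{kernel}
|m(P)(x,y)|\lesssim_Mh^{-n}\big(1+|x-y|/(Ah)\big)^{-M}\quad\text{for every }M .
\end{equation}
This proves \eqref{key} when $h\gtrsim1$, so we assume that $h$ is small.

It is convenient to work with an exact solution of an equation. Let $\psi_k(\tau)=\tau^k\psi(\tau)$ and define the $\ell^2$-valued function
\[
u=\Big(2^{-k}\psi_k\big((P-\tfrac12)/h\big)f\Big)_{k\ge0}.
\]
Let $Z$ be twice the backward shift on $\ell^2$. For an $\ell^2$-valued Schwartz function $\Psi$ we have
\begin{equation}\label{eqn}
Pu=(\tfrac12+hZ)u,\qquad u=\int\Psi(t)e^{-it(P-1/2)/h}f\,dt .
\end{equation}
In particular $e^{-itP/h}u=e^{-it/(2h)}e^{-itZ}u$, so that
\begin{equation}\label{stat}
|e^{-itP/h}u(x)|\sim|u(x)|,\qquad|t|\le1 .
\end{equation}
We set
\[
g_\rho=|u|^2*\omega_\rho .
\]
Since $u=m(P)u$ for a fixed cutoff $m$, \eqref{kernel} gives $|u|^2\lesssim g_h$.

Given $\ep$, we first choose $N$ large and then $\eta>0$ small. We write $A\lessapprox B$ if $A\lesssim_\eta h^{-C\eta}B$ with $C=C(d,N)$. By \eqref{kernel} and magnetic translations, we may assume that \emph{$f$ is supported in the unit ball}, at the cost of such a factor. An error is \emph{negligible} if it is $O(h^M)$ times the appropriate power of $\|f\|_2$, where $M$ can be made as large as we please by increasing $N$. Negligible errors are omitted from inequalities. For example, the part of $g_\rho$, $\rho\le1$, outside $B(0,1/h)$ is negligible.

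\subsection{Euclidean estimates}
Let $\mathcal Eg(X,\sigma)=\int e^{i(\sigma|y|^2-X\cdot y)}g(y)\,dy$.

\begin{thm}\label{euclid}
Let $k\ge2$, $R\ge1$ and $\ep>0$.
\begin{enumerate}
\item[(a)] If $\widehat f$ is supported in $B(0,R)\subset\R^k$, then $\|e^{-i\tau|D|}f\|_{L^{p_k}([-1,1]\times\R^k)}\lesssim_\ep R^\ep\|f\|_{p_k}$.
\item[(b)] If $g$ is supported in the unit ball of $\R^{k-1}$, then $\|\mathcal Eg\|_{L^{p_k}(B(0,R))}\lesssim_\ep R^\ep\|g\|_{p_k}$.
\item[(c)] Let $F\subset\R^k$. The directions of the unit tubes of radius $1/R$ which have a fraction at least $a$ of their volume in $F$ form a set of measure $\lesssim_\ep R^\ep a^{-k}|F|$.
\item[(d)] Let $\theta$ run over boundedly overlapping caps of radius $R^{-1/2}$ in $\mathbb S^{k-1}$. Suppose that $F_\theta$, defined on $\R^{1+k}$, has Fourier support in $\{|\xi|\sim1,\ |\tau-|\xi||\lesssim1/R,\ \xi/|\xi|\in\theta\}$. Then
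\[
\Big\|\sum_\theta F_\theta\Big\|_{p_k}\lesssim_\ep R^\ep\Big\|\Big(\sum_\theta|F_\theta|^2\Big)^{1/2}\Big\|_{p_k}.
\]
\end{enumerate}
\end{thm}

Part (a) is the local smoothing theorem of \cite{OAI} (see \cite[Theorem 1.1]{Wa}), summed over dyadic time intervals. Parts (b) and (c) are well-known consequences of it \cite{Ta}. Part (d) is due to Temur \cite[Theorem 1]{Te}, who derives it from the results of \cite{OAI}. By randomization, (d) also holds for functions with values in a Hilbert space.

We shall also use the local Bessel inequality. If the $m_j$ are bump functions adapted to boundedly overlapping balls of radius $1/\rho$, then, for any $N$,
\begin{equation}\label{bessel}
\textstyle\sum_j|m_j(D)F|^2\lesssim|F|^2*\omega_\rho .
\end{equation}
The next lemma is a standard consequence of (a). When $w$ is independent of $\tau$, it is the Nikodym maximal estimate in $\R^k$.

\begin{lem}\label{rays}
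Suppose that $w(\tau,\cdot)$ is slowly varying on $\R^k$ at scale $\sigma\le1$, uniformly in $\tau$. Then
\[
\Big\|\sup_{|\theta|=1}\int_{-1}^1w(\tau,y+\tau\theta)\,d\tau\Big\|_{L^k(B(0,1))}\lesssim_\ep\sigma^{-\ep}\|w\|_{L^k([-1,1]\times B(0,3))}.
\]
\end{lem}

\begin{proof}
Take $\sigma$-separated points $y_j$, unit vectors $\theta_j$ and numbers $c_j\ge0$. Let $T_j=\{(\tau,x):|\tau|\le1,\ |x-y_j-\tau\theta_j|\le\sigma\}$. By duality it suffices to show
\[
\textstyle\|\sum_jc_j1_{T_j}\|_{k'}\lesssim\sigma^{-\ep}\|\sum_jc_j1_{B(y_j,\sigma)}\|_{k'}.
\]
Let $f_j=e^{i\theta_j\cdot x/\sigma^2}\phi((x-y_j)/\sigma)$, where $\widehat\phi\ge0$ is a bump supported in $B(0,\frac1{10})$. Then $|e^{-i\tau|D|}f_j|\gtrsim1$ on $T_j$. Apply (a) to $\sum_j\pm c_j^{1/2}f_j$ and use Khintchine's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{upper} for $p=\infty$ and $p=p_{n+1}$}
The bound $\|\Pi_\mu\|_{2\to\infty}^2\lesssim\mu^{d-1}$ \cite{Th} gives $\|u\|_\infty^2\lesssim h^{1-n}\|f\|_2^2$ after scaling. This settles $p=\infty$.

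Let $p=p_{n+1}$. We claim that
\begin{equation}\label{lift}
\|u\|_{p_{n+1}}\lessapprox\|f\|_{p_{n+1}}.
\end{equation}
We may replace $f$ by $m(P)f$ in \eqref{eqn}. By \eqref{kernel}, the times $|t|\le h$ are harmless and the times $|t|\ge h^{-\eta}$ are negligible. By periodicity and Minkowski's inequality, it remains to bound $e^{-itP/h}m(P)f$ in $L^p(dt\,dx)$ over the set $|t|\sim T$, $b|t|\le\pi/2$, where $h\le T\le h^{-\eta}$.

For these times the kernel is negligible when $|x-y|\ge h^{-\eta}T$. So it is enough to estimate $e^{-itP/h}f$ on a ball of radius $O(h^{-\eta}T)$ about the origin, for $f$ supported in $B(0,T)$. Put $R=T/h$. Since $|s(t)|\sim T$, \eqref{mehler} gives
\[
|e^{-itP/h}f(x)|\sim R^{n/2}\,|\mathcal E[f(T\cdot)](X,\sigma)|,\qquad X=\frac{Te^{btJ}x}{hs(t)},\quad\sigma=\frac{T^2\cos bt}{2hs(t)} .
\]
The map $(x,t)\mapsto(X,\sigma)$ has Jacobian $\sim(R/T)^{n+1}$, and $|(X,\sigma)|\lessapprox R$. By Theorem \ref{euclid}(b) with $k=n+1$, the norm in question is
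\[
\lessapprox R^{n/2}(T/R)^{(n+1)/p}\|f(T\cdot)\|_p=T^{1/p}\|f\|_p .
\]
This proves \eqref{lift}.

\section{Mass carried by a family of orbits}\label{s3}

In this section $h^{1/2}\le r\le1$ and $\rho=(hr)^{1/2}$. Note that $b\rho\le\rho/r=h/\rho\le h^{1/4}$.

\subsection{Wave packets}
For $z=(y,v)$ let
\[
\varphi_z(x)=(\pi\rho^2)^{-n/4}e^{i\xi\cdot(x-y)/h}e^{-|x-y|^2/(2\rho^2)},\qquad Q(z)=|\la u,\varphi_z\ra|^2 .
\]
With $dz=(2\pi h)^{-n}dy\,dv$, the map $u\mapsto\la u,\varphi_z\ra$ is an isometry into $L^2(dz)$. We use the distance
\[
\dist(z,z')=\rho^{-1}\big(|y-y'|+r|v-v'|\big).
\]
By \eqref{orbit}, the flow distorts it by a bounded factor for $|t|\le r$.

Since $P$ is quadratic, $e^{-itP/h}\varphi_z$ is a Gaussian centred at $z(t)$. Its modulus is
\begin{equation}\label{gauss}
(\pi\rho_t^2)^{-n/4}e^{-|x-y(t)|^2/(2\rho_t^2)},\qquad\rho_t^2=\rho^2\Big(\cos^2bt+\frac{s(t)^2}{r^2}\Big)\sim\rho^2\Big(1+\frac{|s(t)|}r\Big)^2 .
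\end{equation}
For $|t|\le r$ we also have $|\la e^{-itP/h}\varphi_{z'},\varphi_{z(t)}\ra|\lesssim e^{-c\dist(z,z')^2}$.

\begin{lem}\label{transport}
The integral of $Q$ over $\{||v|-1|>h^{-\eta}\rho/r\}$ is negligible. If $W$ is slowly varying at scale $\rho$, then
\[
\int W|u|^2\,dx\sim\int W(y(t))\,Q(z)\,dz,\qquad|t|\le r .
\]
\end{lem}

\begin{proof}
We have $\|(P-\frac12|v|^2)^M\varphi_z\|_2\lesssim_M((1+|v|)\rho/r)^M$, while the spectrum of $u$ lies within $h$ of $\frac12$. Together with the spatial decay \eqref{kernel}, this gives the first claim.

The integral of $Q$ in $v$ is $|u|^2*|\varphi_0|^2$, so the second claim holds for $t=0$. Since $e^{-itZ}$ is bounded and invertible, $Q(z(t))\sim|\la e^{-itP/h}u,\varphi_{z(t)}\ra|^2$. Expanding $u$ in the $\varphi_{z'}$ and using the Cauchy--Schwarz inequality, we obtain
\[
Q(z(t))\lesssim\int e^{-c\dist(z,z')^2}Q(z')\,dz',\qquad|t|\le r .
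\]
Both $W(y)$ and $W(y(t))$ vary at most polynomially in $\dist$, and the flow preserves $dz$. Applying the last inequality with $t$ and with $-t$ gives the two required bounds.
\end{proof}

\subsection{The mass estimate}
We define the mean and the median of $W$ along an arc by
\begin{gather*}
\cA W(z)=\frac1r\int_0^rW(y(t))\,dt,\\
\med W(z)=\sup\big\{a:\ |\{t\in[0,r]:W(y(t))\ge a\}|\ge r/2\big\}.
\end{gather*}
The median satisfies an estimate in which only the scales between $r$ and $1$ cause a loss.

\begin{prop}\label{mass}
Let $1\le q\le n+1$, and let $W$ be slowly varying at scale $\rho$. Then
\[
\int_{|v|\le2}\med W\cdot Q\,dz\lessapprox r^{-(n+1-q)/q}\,\|W\|_q\|f\|_{p_q}^2 .
\]
\end{prop}

\begin{proof}
Let $F$ be a nonempty union of lattice cubes of side $\rho$. Let $\Gamma$ be the set of $z$ with $|v|\le2$ such that $y(t)\in F$ for at least half of the times $t\in[0,r]$. We claim that
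\begin{equation}\label{level}
\int_\Gamma Q\,dz\lessapprox\big(r^{q-n-1}|F|\big)^{1/q}\|f\|_{p_q}^2 .
\end{equation}
To deduce the proposition, normalize $\|W\|_q=1$, so that $W\le h^{-C}$. For $1\le a\le h^{-C}$, apply \eqref{level} to the union of the cubes meeting $\{W>a\}$, which has measure $O(a^{-q})$, and integrate in $a$. The levels $a\le1$ contribute $O(\|f\|_2^2)$.

The map $f\mapsto1_\Gamma(z)\la u,\varphi_z\ra$ is linear. By interpolation, it suffices to prove \eqref{level} for $q=n+1$ and $q=1$.

For $q=n+1$ we use $1_\Gamma\lesssim\cA(1_F*\omega_\rho)$. Lemma \ref{transport} bounds the left side of \eqref{level} by $\int(1_F*\omega_\rho)|u|^2$, and H\"older's inequality and \eqref{lift} finish this case.

Let $q=1$. By \eqref{eqn}, it suffices to show for each $|t|\le h^{-\eta}$ that
\[
\int_\Gamma|\la f,e^{itP/h}\varphi_z\ra|^2\,dz\lessapprox r^{-n}|F|\,\|f\|_\infty^2 .
\]
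Let $\Sigma$ be the union of the balls $B(y(-t),h^{-\eta}\rho_t)$ over $z\in\Gamma$. The measure of $\Gamma$ is $O(h^{-n}|F|)$, so \eqref{gauss} allows us to replace $f$ by $1_\Sigma f$. The integral is then at most $|\Sigma|\,\|f\|_\infty^2$. It remains to prove
\begin{equation}\label{shadow}
|\Sigma|\lessapprox r^{-n}|F| .
\end{equation}

By \eqref{orbit} and \eqref{gauss}, each point of $\Sigma$ is the position at time $-t$ of some $z'$ with $\dist(z',\Gamma)\lesssim h^{-\eta}$. Let $F^*$ be the $Ch^{-\eta}\rho$-neighbourhood of $F$, so that $|F^*|\lessapprox|F|$. Then from every $y\in\Sigma$ there starts an orbit of speed at most $3$ whose $\rho$-neighbourhood lies in $F^*$ for half of the times $\tau\in[t,t+r]$.

Reduce these times modulo $\pi/b$, so that $b|\tau|\le\pi/2$, and let $I$ be the image of $[t,t+r]$. Discard the times $|\tau|\le r/8$ and decompose dyadically. We may then assume that the good times contain a subset of $I\cap\{|\tau|\sim T\}$ of measure $\gtrsim r/\log(1/h)$, for one $T$ with $r\lesssim T\lesssim h^{-\eta}$.

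Now restrict $y$ to a cube of side $T$, which we translate to the origin. Only the part of $F^*$ in $B(0,CT)$ matters. The map
\[
(x,\tau)\mapsto(X,\sigma)=\Big(\frac{e^{b\tau J}x}{s(\tau)},\ \frac{T\cos b\tau}{s(\tau)}\Big)
\]
has Jacobian $\sim T^{-n-1}$, and $|\sigma|\lesssim1$. By \eqref{orbit}, it sends an orbit from $y$ to the line $X=\xi+\sigma y/T$. So the image of $F^*\times I$ occupies a fraction $\gtrsim r/(T\log(1/h))$ of a tube of radius $\sim\rho/T$ and slope $y/T$. Theorem \ref{euclid}(c) with $k=n+1$ shows that the set of such $y$ has measure
\[
\lessapprox T^n(T/r)^{n+1}T^{-n-1}r\,|F^*\cap B(0,CT)|=(T/r)^n|F^*\cap B(0,CT)| .
\]
Summing over the cubes gives \eqref{shadow}.
\end{proof}

\section{$L^{p_n}$ bounds via the light cone}\label{s4}

The main point of this section is that the oscillation of $u$ below the scale $h^{3/5}$ costs nothing in $L^{p_n}$.

\begin{prop}\label{smooth}
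If $h\le\rho\le h^{3/5}$, then $\|g_\rho\|_{n'}\lessapprox\|g_{h^{1/2}\rho^{1/6}}\|_{n'}$.
\end{prop}

\subsection{Proof of Proposition \ref{upper} for $p=p_n$}
Assume Proposition \ref{smooth}. Starting from $\rho=h$, the iterates of $\rho\mapsto h^{1/2}\rho^{1/6}$ increase to $h^{3/5}$, and they exceed $h^{3/5+\ep}$ after $O_\ep(1)$ steps. Also $\omega_\rho\le(\rho'/\rho)^n\omega_{\rho'}$ for $\rho\le\rho'$. If $\eta$ is small enough, it follows that
\begin{equation}\label{iter}
\|u\|_{p_n}^2\lesssim\|g_h\|_{n'}\lesssim h^{-(n+1)\ep}\|g_{h^{3/5}}\|_{n'} .
\end{equation}

Now let $r=h^{1/5}$ and $\rho=(hr)^{1/2}=r^3$. Let $w\ge0$, $\|w\|_n=1$, and put $W=w*\omega_\rho$. Define
\[
\mathcal NW(y)=\sup_{|v|=1}\frac1r\int_{-r}^rW(y(t))\,dt .
\]
This function is slowly varying at scale $\rho$. We claim that $\|\mathcal NW\|_n\lessapprox1$.

By translation invariance, consider $|y|\le r$. Then $|\xi|=1+O(r)$, so $\tau:=t|\xi|=t+O(r^2)$ for $|t|\le r$. Hence \eqref{orbit} gives
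\[
y(t)=e^{-btJ}(y+t\xi)+O(r^3)=e^{-b\tau J}\big(y+\tau\xi/|\xi|\big)+O(r^3).
\]
So the mean of $W$ along the orbit is dominated by the mean of $W(e^{-b\tau J}x)$ along a light ray from $(0,y)$. Lemma \ref{rays}, rescaled, gives $\|\mathcal NW\|_{L^n(B(0,r))}\lessapprox\|W\|_{L^n(B(0,Cr))}$. Summing over balls proves the claim.

If $||v|-1|\le h^{-\eta}\rho/r$, then normalizing the velocity moves an arc of length $r$ by $O(h^{-\eta}\rho)$. Therefore $\cA W(z)\lessapprox\mathcal NW(y(t))$ for every $t\in[0,r]$, and so $\cA W\lessapprox\med\mathcal NW$. By Lemma \ref{transport} and Proposition \ref{mass} with $q=n$,
\[
\int wg_\rho=\int W|u|^2\sim\int\cA W\cdot Q\,dz\lessapprox r^{-1/n}\|f\|_{p_n}^2 .
\]
Thus $\|g_{h^{3/5}}\|_{n'}\lessapprox h^{-1/(5n)}\|f\|_{p_n}^2$. With \eqref{iter}, this proves \eqref{key} for $p=p_n$.

\subsection{Proof of Proposition \ref{smooth}}
Put $r=\rho^{1/3}$. We move a given ball of radius $r$ to the origin by a magnetic translation, and dilate it to unit size. This replaces $h$, $b$, $\rho$ and $h^{1/2}\rho^{1/6}$ by
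\[
\hbar=h/r,\qquad\beta=br,\qquad\varrho=r^2,\qquad\hbar^{1/2},
\]
respectively. The hypothesis on $\rho$ gives
\begin{equation}\label{param}
\hbar\le h^{2/3},\qquad\max(\hbar,\beta^2)\le\varrho\le\hbar^{1/2}.
\end{equation}
We keep the letters $u$, $g$, $L$ for the rescaled objects. It suffices to prove
\begin{equation}\label{local}
\|g_\varrho\|_{L^{n'}(B(0,h^\eta/4))}\lessapprox\|g_{\hbar^{1/2}}\|_{L^{n'}(B(0,1))}.
\end{equation}
We use the standard calculus of $\hbar$-pseudodifferential operators \cite{Zw}.

\subsubsection*{A perturbed half-wave equation}
Let $\chi\in C_c^\infty$ be radial and equal to $1$ on $B(0,10)$. Set
\[
U(\tau,y)=e^{-i\tau/\hbar}\chi(y)\,u(e^{-\beta\tau J}y),\qquad\text{so that}\quad i\hbar\partial_\tau U=(1+\beta L)U .
\]
On $B(0,10)$, the first identity in \eqref{eqn} reads
\[
\big((1+\beta L)^2-|\hbar D|^2\big)U=\big(\beta^2(L^2+|y|^2)-2\hbar rZ\big)U .
\]
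By ellipticity, $U$ has its frequencies in $\frac12<|\hbar D|<2$ up to a negligible error, and we discard the others. Since $L$ commutes with $|\hbar D|$, the operator on the left equals $(1+\beta L+|\hbar D|)(1+\beta L-|\hbar D|)$. The first factor is elliptic on the microsupport of $U$. Applying its parametrix, we get
\begin{equation}\label{half}
(1+\beta L-|\hbar D|)U=(\beta^2E+\hbar E')U+\mathcal R .
\end{equation}
Here $E$ and $E'$ have symbols in a bounded subset of $C_c^\infty(\R^n\times(\R^n\setminus0))$. The operator $E$ is scalar and self-adjoint, while $E'$ involves $Z$. The term $\mathcal R$ comes from derivatives of $\chi$, and is negligible on $B(0,9)$.

Let $E_\tau=e^{-i\tau|D|}Ee^{i\tau|D|}$, and define $E'_\tau$ likewise. By Egorov's theorem, for $|\tau|\le1$ both have kernels $O_M(\hbar^{-n}(1+|x-y|/\hbar)^{-M})$.

Fix $|y_0|\le1$ and $\varrho\le\sigma\le\hbar^{1/2}$, and put $m=\omega_\sigma(\cdot-y_0)^{1/2}$. We have $|m(x)/m(y)-1|\lesssim\sigma^{-1}|x-y|(1+|x-y|/\sigma)^{N}$. So Schur's test gives
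\begin{equation}\label{comm}
\|mE_\tau m^{-1}\|_{2\to2}+\|mE'_\tau m^{-1}\|_{2\to2}\lesssim1,\qquad\|[m,E_\tau]m^{-1}\|_{2\to2}\lesssim\hbar/\sigma .
\end{equation}
Moreover, $\|me^{-i\tau|D|}\mathcal R\|_2$ is negligible, by finite propagation speed and the decay of $m$.

\subsubsection*{Comparison with a free wave}
Let $V(\tau)=e^{-i\tau|D|}U(0)$. For fixed $|\tau|\le1$, the function $Y(t)=e^{-i(\tau-t)|D|}U(t)$ joins $V(\tau)$ to $U(\tau)$. By \eqref{half},
\[
i\hbar\,\partial_tY=(\beta^2E_{\tau-t}+\hbar E'_{\tau-t})Y+e^{-i(\tau-t)|D|}\mathcal R(t) .
\]
Since $E_{\tau-t}$ is self-adjoint, it contributes to $\partial_t\|mY\|_2^2$ only through its commutator with $m$. Thus \eqref{comm} yields
\[
\big|\partial_t\|mY\|_2^2\big|\lesssim(1+\beta^2/\sigma)\|mY\|_2^2 .
\]
By \eqref{param}, $\beta^2\le\sigma$. Gronwall's inequality, in both time directions, therefore gives
\begin{equation}\label{compare}
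(|V(\tau)|^2*\omega_\sigma)(y_0)\sim g_\sigma(e^{-\beta\tau J}y_0),\qquad|\tau|,|y_0|\le1,\quad\varrho\le\sigma\le\hbar^{1/2}.
\end{equation}

\subsubsection*{The square function}
Let $V=\sum_\theta V_\theta$ be a smooth decomposition into frequency sectors of aperture $\hbar^{1/2}$. Multiply $V$ by a Schwartz cutoff with compact Fourier support, adapted to the ball $B(0,h^\eta)\subset\R^{1+n}$. Theorem \ref{euclid}(d) with $k=n$, applied after grouping $\lessapprox1$ neighbouring sectors, gives
\begin{equation}\label{sq}
\big\||V|^2\big\|_{L^{n'}(B(0,h^\eta))}\lessapprox\Big\|\sum_\theta|V_\theta|^2\Big\|_{L^{n'}(B(0,1))}.
\end{equation}
We claim that, with $\sigma=\hbar^{1/2}$,
\begin{equation}\label{iso}
\sum_\theta|V_\theta(\tau,y_0)|^2\lesssim(|V(\tau)|^2*\omega_\sigma)(y_0),\qquad|\tau|,|y_0|\le1 .
\end{equation}
This is false for general free waves. It holds here because \eqref{half} locally determines the radial frequency.

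Let $c(\xi)=|\xi|-1-\beta\la Jy_0,\xi\ra$, a function whose radial derivative is $\sim1$. Cut each sector smoothly into the pieces where $c(\hbar D)/\sigma=j+O(1)$, $j\in\mathbb Z$. These pieces lie in boundedly overlapping frequency balls of radius $O(\sigma/\hbar)=O(1/\sigma)$. Apply the Cauchy--Schwarz inequality with the weights $1+j^2$, and then \eqref{bessel} with $N+1$ in place of $N$. The left side of \eqref{iso} is thereby bounded by
\[
\int\big(|V|^2+\sigma^{-2}|c(\hbar D)V|^2\big)\frac{\omega_\sigma(y-y_0)}{1+|y-y_0|^2/\sigma^2}\,dy .
\]
Now write
\[
c(\hbar D)V=(|\hbar D|-1-\beta L)V+\beta\la J(y-y_0),\hbar D\ra V .
\]
The second term is acceptable, because $V$ has frequencies $O(1/\hbar)$. The operator in the first term commutes with $e^{-i\tau|D|}$. By \eqref{half}, that term equals $-(\beta^2E_\tau+\hbar E'_\tau)V-e^{-i\tau|D|}\mathcal R(0)$. Since $\beta^2+\hbar\lesssim\sigma$, \eqref{comm} gives \eqref{iso}.

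Finally, we apply in turn \eqref{compare} with $\sigma=\varrho$, Young's inequality, \eqref{sq}, \eqref{iso}, and \eqref{compare} with $\sigma=\hbar^{1/2}$. This yields \eqref{local}. \qed

\section{$L^{p_{n-1}}$ bounds via projections}\label{s5}

Throughout this section $q=n-1$ and $\|f\|_{p_q}=1$. Put
\[
\mathcal D(\rho)=\rho^{1/q}\|g_\rho\|_{q'} .
\]

\begin{prop}\label{recur}
If $h\le\rho\le h^\ep$, then $\mathcal D(\rho)\lessapprox h^{-\ep}+\sup\{\mathcal D(\sigma):\rho^{1-\ep}\le\sigma\le1\}$.
\end{prop}

This completes the proof of Proposition \ref{upper}. Indeed, for $\sigma\ge h^\ep$ the $L^2$ bound gives $\mathcal D(\sigma)\lesssim h^{-\ep}$. This range is reached from $\rho=h$ in $O_\ep(1)$ steps. Hence $\|u\|_{p_q}^2\lesssim\|g_h\|_{q'}\lesssim h^{-1/q-2\ep}$ if $\eta$ is small enough, which is \eqref{key} for $p=p_{n-1}$.

To prove Proposition \ref{recur}, fix $\rho$ and set
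\[
r=\rho^{1/2},\qquad\rho_1=(hr)^{1/2},\qquad\rho_2=\max(\rho,\rho_1).
\]
For a unit vector $e$, let $\pi_e$ be the orthogonal projection onto $e^\perp\cong\R^q$. Let $X_e$ denote integration along the lines parallel to $e$, and put $\omega'_\sigma=X_e\omega_\sigma$.

\subsection{Descent to $\R^{n-1}$}

\begin{lem}\label{annuli}
Let $F_j$ be functions on $\R^q$, indexed by a measure space. Suppose that $\widehat F_j$ is supported in $\{|\xi|\lesssim1/h,\ ||\xi|^2-a_j|\lesssim\rho_1^{-2}\}$ for some $a_j\in\R$. Then
\[
\Big\|\int|F_j|^2\,dj\Big\|_{q'}\lessapprox\Big\|\int|F_j|^2*\omega'_{\rho_1}\,dj\Big\|_{q'} .
\]
\end{lem}

\begin{proof}
The indices with $a_j\lesssim\rho_1^{-2}$ are covered by \eqref{bessel}. After a dyadic decomposition we may therefore assume that $a_j\sim a\gg\rho_1^{-2}$. Let $T=a^{1/2}\rho_1^2$, and let $\Theta$ be a Schwartz function with compact Fourier support. The vector-valued function
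\[
\big(\Theta(\tau/T)e^{i\tau\sqrt{a_j}}F_j(y)\big)_j
\]
has Fourier support within $O(1/T)$ of the cone, at height $\sim a^{1/2}$. Apply Theorem \ref{euclid}(d) with $k=q$ and $R=a\rho_1^2$. The dependence on $\tau$ factors out of both sides. For each $j$, the sectors cut the support of $\widehat F_j$ into pieces of diameter $O(1/\rho_1)$, so \eqref{bessel} finishes the proof.
\end{proof}

\begin{lem}\label{proj}
Let $B$ be a ball of radius $r$, and let $B^*$ be its dilate by $h^{-\eta}$. For every unit vector $e$,
\[
\|g_\rho\|_{L^{q'}(B)}\lessapprox\rho^{-1/q}\|X_e(1_{B^*}g_{\rho_2})\|_{L^{q'}(e^\perp)} .
\]
\end{lem}

\begin{proof}
If $\rho\ge\rho_1$, this is H\"older's inequality together with the slow variation of $g_\rho$. Suppose that $\rho<\rho_1$, and centre $B$ at the origin.

Let $V(\tau)=e^{-i\tau h|D|^2/2}u$ be the free Schr\"odinger evolution. Comparing its kernel with \eqref{mehler} gives the lens transform
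\[
|V(\tau,y)|=(\cos bt)^d\,\big|(e^{-itP/h}u)(\cos bt\;e^{-btJ}y)\big|,\qquad\tau=b^{-1}\tan bt .
\]
For $|\tau|,|y|\le h^{-\eta}r$, the point $\cos bt\,e^{-btJ}y$ is within $O(h^{-2\eta}\rho)$ of $y$. So, by \eqref{stat}, on this region
\begin{equation}\label{lens}
g_\sigma(y)\lessapprox(|V(\tau)|^2*\omega_\sigma)(y)\lessapprox g_\sigma(y),\qquad\sigma\ge\rho .
\end{equation}

Let $F=\Theta(\tau/r,y/r)V$, where $\Theta$ is a Schwartz function with compact Fourier support and $|\Theta|\ge1$ on $B(0,3)$. Put $G=r^{-1}\int|F|^2d\tau$. By \eqref{lens} and Young's inequality in the variable parallel to $e$,
\[
\|g_\rho\|_{L^{q'}(B)}\lessapprox\|G*\omega_\rho\|_{q'}\lesssim\rho^{-1/q}\|X_eG\|_{q'} .
\]

The function $u$ is microlocalized where $|hD-bJx|\le2$. Hence $F$ has spatial frequencies $O(1/h)$, up to a negligible error which we discard. Its Fourier transform, in the variables $(\nu,\xi)$ dual to $(\tau,y)$, is then supported where
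\[
\big||\xi|^2+2\nu/h\big|\lesssim1/(hr)=\rho_1^{-2}.
\]
Apply Plancherel's theorem in $\tau$ and $y\cdot e$. This writes $X_eG$ as $\int|F_j|^2dj$, where $j=(\nu,\xi\cdot e)$ and the $F_j$ are as in Lemma \ref{annuli}. Thus
\[
\|X_eG\|_{q'}\lessapprox\|X_e(G*\omega_{\rho_1})\|_{q'}.
\]
Finally, $G*\omega_{\rho_1}\lessapprox1_{B^*}g_{\rho_1}$ by \eqref{lens} and the decay of $\Theta$.
\end{proof}

\subsection{Proof of Proposition \ref{recur}}
For a family $H=(H_e)$ of functions on the hyperplanes $e^\perp$, put
\[
X^*H(x)=\int_{\mathbb S^{n-1}}H_e(\pi_ex)\,de,\qquad\|H\|_q^q=\int_{\mathbb S^{n-1}}\|H_e\|_q^q\,de .
\]
Cover $B(0,1/h)$ by boundedly overlapping balls $B$ of radius $r$. Raise the inequality of Lemma \ref{proj} to the power $q'$, integrate in $e$ and sum in $B$. By duality there are nonnegative families $G_B$ with $\sum_B\|G_B\|_q^q=1$ such that
\[
\mathcal D(\rho)\lessapprox\int wg_{\rho_2},\qquad w=\sum_B1_{B^*}X^*G_B .
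\]
We use the wave packets of Section \ref{s3} with the present $r$; their width is $\rho_1\le\rho_2$. By Lemma \ref{transport},
\begin{equation}\label{dual}
\mathcal D(\rho)\lessapprox\int_{|v|\le2}\cA(w*\omega_{\rho_2})\,Q\,dz .
\end{equation}

Let $H_{B,e}(y)$ be the supremum of the means of $G_{B,e}*\omega'_{\rho_2}$ over the segments in $e^\perp$ of length at most $2r$ which contain $y$. This function is slowly varying at scale $\rho_2$. Lemma \ref{rays} with $k=q$, applied to each dyadic length, gives $\|H_B\|_q\lessapprox\|G_B\|_q$. For $|v|\le2$, the arc $\{y(t):0\le t\le r\}$ lies within $O(r^2)=O(\rho)$ of a segment. Consequently,
\begin{equation}\label{arc}
\cA(w*\omega_{\rho_2})(z)\lesssim W(y(t))\quad\text{for all }t\in[0,r],\qquad W:=\sum_B1_{3B^*}X^*H_B .
\end{equation}

We claim that, with $\sigma$ ranging over dyadic multiples of $\rho_2$,
\begin{equation}\label{split}
W\lesssim\sum_{\rho_2\le\sigma\le r}w_\sigma*\omega_\sigma,\qquad w_\sigma\ge0,\quad\|w_\sigma\|_q\lessapprox\sigma^{1/q}.
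\end{equation}
Let $\kappa\ge0$ be a radial Schwartz function on $\R^q$ with integral one, $\kappa(0)>0$, and compact Fourier support. Write $\kappa_\sigma=\sigma^{-q}\kappa(\cdot/\sigma)$. Then $H_B\lesssim H_B*\kappa_{\rho_2}$, and the right side telescopes into the pieces $H_B^\sigma=H_B*(\kappa_\sigma-\kappa_{2\sigma})$ and a last term $H_B*\kappa_\sigma$ with $\sigma\sim r$.

The Fourier slice theorem gives $\|X^*H\|_2\lesssim\||D|^{-1/2}H\|_2$, and trivially $\|X^*H\|_\infty\lesssim\|H\|_\infty$. By interpolation,
\[
\|X^*H_B^\sigma\|_q\lesssim\sigma^{1/q}\|H_B\|_q .
\]
As $X^*H_B^\sigma$ has frequencies $O(1/\sigma)$, we may take $w_\sigma=\sum_B1_{3B^*}(|X^*H_B^\sigma|*\omega_\sigma)$. For the last term we take $w_\sigma=\sum_B1_{3B^*}X^*(H_B*\omega'_\sigma)$, whose norm is $\lessapprox r^{1/q}$ by Fubini's theorem. This proves \eqref{split}.

Let $W^\flat$ and $W^\sharp$ be the parts of the sum in \eqref{split} with $\sigma<\rho^{1-\ep}$ and $\sigma\ge\rho^{1-\ep}$, respectively. For at least half of the times $t\in[0,r]$ we have $W^\sharp(y(t))\le2\cA W^\sharp(z)$. So \eqref{arc} implies
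\[
\cA(w*\omega_{\rho_2})\lesssim\med W^\flat+\cA W^\sharp .
\]
By Proposition \ref{mass} and $r^2=\rho$, the first term contributes to \eqref{dual}
\[
\lessapprox r^{-2/q}\rho^{(1-\ep)/q}=\rho^{-\ep/q}\le h^{-\ep}.
\]
By Lemma \ref{transport}, the second term contributes
\[
\lesssim\sum_{\sigma\ge\rho^{1-\ep}}\int w_\sigma g_\sigma\lessapprox\sup_{\rho^{1-\ep}\le\sigma\le1}\mathcal D(\sigma).
\]
This proves Proposition \ref{recur}. \qed

\section{Concentration near a hyperboloid}\label{s6}

We now prove Proposition \ref{lower}. By duality we may assume that $1/p=1/2+\gamma$. Take $K=b=1$, so that $h=1/(2\lambda)$, and put $r=h^{1/5}$. Choose $\chi\in C_c^\infty((\frac\pi8,\frac{3\pi}8))$ equal to $1$ near $\frac\pi4$, and let
\[
\mathcal T=\int\chi(t)e^{-it(P-1/2)/h}\,dt .
\]
Up to a dilation, $\mathcal T=\sum_\mu\widehat\chi(\mu-\lambda)\Pi_\mu$. So the hypothesis gives $\|\mathcal T\|_{p\to p}\lesssim h^{-\delta}$, and it suffices to show
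\begin{equation}\label{goal}
\|\mathcal T\|_{p\to p}\gtrsim r^{\frac12-(n+1)\gamma}.
\end{equation}

\subsection{A single orbit}
Let $y(t)$ be an orbit of unit speed, with momentum $\xi(t)$. Fix small constants $c_0,c>0$. Let $T$ be the $r^3$-neighbourhood of $\{y(\tau):|\tau|\le r\}$, and let $S$ be the $cr^2$-neighbourhood of $\{y(t):|t-\frac\pi4|\le c_0\}$. We claim that there is a function $f$ with
\begin{equation}\label{beam}
|f|=1_T,\qquad|\mathcal Tf|\gtrsim r^{(n+1)/2}\quad\text{on }S .
\end{equation}

By \eqref{mehler} and stationary phase at $\sin t=|x-x'|$, on $S\times T$ we have
\[
\mathcal T(x,x')=C\,h^{-(n-1)/2}e^{i\Phi(x,x')/h}\big(a(x,x')+O(h)\big),\qquad a\sim1 .
\]
Here $C\ne0$, and $\Phi$ is the critical value of $\frac t2+\frac{\cot t}2|x-x'|^2+\la Jx',x\ra$. From \eqref{orbit} one finds that
\[
\nabla_x\Phi=\xi(t),\qquad\nabla_{x'}\Phi=-\xi(\tau)\qquad\text{at }(x,x')=(y(t),y(\tau)).
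\]
In particular, $\Phi(y(t),y(\tau))$ is the sum of a function of $t$ and a function of $\tau$.

Write $x=y(t)+\zeta$ and $x'=y(\tau)+\zeta'$, with $|\zeta|\le cr^2$ and $|\zeta'|\le r^3$, the parameters depending measurably on the points. Taylor's formula gives
\begin{multline*}
\Phi(x,x')=\Phi(y(t),y(\tau))+\xi(t)\cdot\zeta-\xi(\tau)\cdot\zeta'+\tfrac12\la\nabla_x^2\Phi(y(t),y(0))\zeta,\zeta\ra\\
+O\big(r|\zeta|^2+|\zeta||\zeta'|+|\zeta'|^2+|\zeta|^3\big).
\end{multline*}
Thus $\Phi(x,x')=\Phi_1(x)+\Phi_2(x')+O(ch+rh)$. Take $f=1_Te^{-i\Phi_2/h}$ with $c$ small. Since $|T|\sim r^{3n-2}$, we obtain $|\mathcal Tf|\gtrsim h^{-(n-1)/2}|T|\sim r^{(n+1)/2}$ on $S$, as claimed.

\subsection{The family of orbits}
Fix a $J$-invariant subspace $\R^4\subset\R^n$; this is where $d\ge2$ is needed. Fix a unit vector $e\in\R^4$. For each orthonormal pair $\theta,\alpha\in\R^4\cap e^\perp$, put $\xi_0=(e+\theta)/\sqrt2$ and
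\[
y(t)=e^{-tJ}(r\alpha\cos t+\kappa\xi_0\sin t).
\]
Here $\kappa>0$ is determined by $|\kappa\xi_0-rJ\alpha|=1$, so that
\[
\kappa=1+r\la\xi_0,J\alpha\ra+O(r^2).
\]
By \eqref{orbit}, these are orbits of unit speed.

\subsubsection*{Concentration for $|t|\le r$}
The point $x=r\alpha+t\kappa\xi_0$ lies on the hyperboloid
\[
\mathcal H=\{x\in\R^4:\ |x|^2-2\la x,e\ra^2=r^2\},
\]
and $t=\sqrt2\la x,e\ra+O(r^2)$. Since $|x|\lesssim r$,
\[
y(t)=e^{-tJ}x+O(r^3)=e^{-\sqrt2\la x,e\ra J}x+O(r^3).
\]
So all the tubes $T$ lie within $O(r^3)$ of a single Lipschitz image of $\mathcal H\cap B(0,Cr)$. That image is covered by $O(r^{-6})$ balls of radius $r^3$. Hence the union $F$ of these tubes satisfies
\begin{equation}\label{small}
|F|\lesssim r^{3n-6}.
\end{equation}

\subsubsection*{Separation near $t=\pi/4$}
Parametrize $\alpha$ locally by $\theta$ and an angle $\phi$ in the plane $\Lambda=\R^4\cap\{e,\theta\}^\perp$, and write $\dot\alpha=\partial_\phi\alpha$. The two vectors $e^{tJ}\partial_\theta y$ span $\Lambda$, up to errors $O(r)$. Moreover,
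\begin{align*}
e^{tJ}\partial_ty&=\xi_0\cos t-J\xi_0\sin t+O(r),\\
e^{tJ}\partial_\phi y&=r\big(\dot\alpha\cos t+\la\xi_0,J\dot\alpha\ra\,\xi_0\sin t\big)+O(r^2).
\end{align*}
We compute modulo $\Lambda$ in the basis $\xi_0$, $\xi_1=(\theta-e)/\sqrt2$. Since $\dot\alpha\in\Lambda$ and $\la J\xi_0,\xi_1\ra=\la Je,\theta\ra$, the Jacobian of $(t,\theta,\phi)\mapsto y(t)$ is
\[
\pm\tfrac12r\sin^4t\;\la Je,\theta\ra\,\la J\xi_0,\dot\alpha\ra+O(r^2).
\]
Choose $\theta$ with $0<\la Je,\theta\ra<1$. Then $J\xi_0$ has a nonzero component in $\Lambda$, so we can choose $\phi$ with $\la J\xi_0,\dot\alpha\ra\ne0$. The Jacobian is then $\sim r$ on a fixed small box around $(\frac\pi4,\theta,\phi)$.

At $r=0$, the map does not depend on $\phi$ and parametrizes a hypersurface. Flatten this hypersurface and divide the normal coordinate by $r$. The resulting map is smooth and nondegenerate up to $r=0$. By the inverse function theorem, the image $\Omega\subset\R^4$ of the box has measure $\gtrsim r$.

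We have $|\partial_\theta y|\lesssim1$ and $|\partial_\phi y|\lesssim r$. Let $\theta$ run over a $c'r^2$-net and $\phi$ over a $c'r$-net, with $c'$ small. This selects $O(r^{-5})$ orbits, whose tubes $S_j$ cover the product of $\Omega$ with a ball of radius $cr^2/2$ in $\R^{n-4}$. Thus
\begin{equation}\label{large}
\Big|\bigcup_jS_j\Big|\gtrsim r^{2n-7}.
\end{equation}

\subsection{Proof of \eqref{goal}}
Let $f_j$ be the functions in \eqref{beam} for the selected orbits. By \eqref{beam} and \eqref{large},
\[
\Big\|\Big(\sum_j|\mathcal Tf_j|^2\Big)^{1/2}\Big\|_p\gtrsim r^{\frac{n+1}2+(2n-7)(\frac12+\gamma)}.
\]
By H\"older's inequality and \eqref{small},
\[
\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p\le|F|^\gamma\Big(\sum_j|T_j|\Big)^{1/2}\lesssim r^{(3n-6)\gamma+\frac{3n-7}2}.
\]
By the Marcinkiewicz--Zygmund inequality, $\|\mathcal T\|_{p\to p}$ is at least a constant times the quotient of these two quantities. The quotient is $\gtrsim r^{\frac12-(n+1)\gamma}$. This proves \eqref{goal}, and with it Proposition \ref{lower} and Theorem \ref{main}. \qed

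\end{document}
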